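\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ch}{\mathrm{ch}'}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\title{List edge colorings of pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A $1$-factorization of a $d$-regular graph is a proper edge coloring with $d$ colors. Ferber and Jain proved that $(n,d,\lambda)$-graphs of even order and large degree have one whenever $\lambda\le d^{1-\eps}$. We show that if $\lambda\le d/\log^Cn$, where $C$ is an absolute constant, then a proper coloring exists even when every edge must take its color from its own, arbitrary, list of $d$ colors. For odd $n$ the same holds with lists of size $d+1$. Both list sizes are optimal, so these graphs satisfy the List Edge Coloring Conjecture. They include all large complete graphs and almost all $d$-regular graphs of at least polylogarithmic degree.
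\end{abstract}

\section{Introduction}

The \emph{chromatic index} $\chi'(G)$ is the least number of matchings into which the edges of $G$ can be partitioned. By Vizing's theorem it equals $\Delta(G)$ or $\Delta(G)+1$. The \emph{list chromatic index} $\ch(G)$ is the least $k$ such that, however each edge $e$ is given a list $L(e)$ of $k$ colors, there is a proper edge coloring in which every edge gets a color from its list. Equal lists show that $\ch(G)\ge\chi'(G)$. The \emph{List Edge Coloring Conjecture} asserts that equality always holds.

Galvin \cite{Gal} proved the conjecture for bipartite graphs; see also \cite{BKW}. Kahn \cite{Kahn} proved it asymptotically, and Molloy and Reed \cite{MR} reduced the error term to $O(\sqrt\Delta\log^4\Delta)$. Exact results for non-bipartite regular graphs are scarce. H\"aggkvist and Janssen \cite{HJ} settled complete graphs of odd order, and Schauz \cite{Sch} those of prime degree. Further special families appear in \cite{EG,Jaf}.

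\subsection{Regular expanders satisfy the conjecture}

An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose adjacency eigenvalues, other than the largest, have absolute value at most $\lambda$. Ferber and Jain \cite{FJ} proved that such a graph has $\chi'(G)=d$ if $n$ is even, $\lambda\le d^{1-\eps}$ and $d\ge d_0(\eps)$. Ferber, Frederickson, Mao, Yepremyan and Zhu later weakened the hypothesis.

\begin{theorem}[\cite{FFMYZ}]\label{known}
There is $d_0$ such that every $(n,d,\lambda)$-graph with $n$ even, $d\ge d_0$ and $\lambda\le d/12$ has a $1$-factorization.
\end{theorem}

Our main result strengthens the conclusion.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every $(n,d,\lambda)$-graph $G$ with $d\ge2$ and $\lambda\le d/\log^Cn$ satisfies $\ch(G)=\chi'(G)$. The common value is $d$ if $n$ is even and $d+1$ if $n$ is odd.
\end{theorem}

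\begin{remark}
Thus $\chi'$ may be replaced by $\ch$ in the theorem of Ferber and Jain whenever $d\ge\log^{C/\eps}n$. Our proof does not reach smaller degrees.
\end{remark}

\subsection{Complete graphs and almost all regular graphs}

The complete graph has $\lambda=1$. A random $d$-regular graph $G_{n,d}$ has $\lambda=O(\sqrt d)$ asymptotically almost surely; see \cite{TY} and the references there. This gives the following.

\begin{corollary}
We have $\ch(K_n)=n-1$ for all large even $n$. If $n$ is even and $\log^{3C}n\le d\le n-1$, then asymptotically almost surely $\ch(G_{n,d})=d$.
\end{corollary}

\subsection{Outline of the proof}

Two quite different list assignments leave no room to spare. In the first, all lists are equal, so every color must form a perfect matching. In the second, every vertex has $d/2$ private colors and every edge lists the private colors of its two ends, so every color must be used.

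Section~\ref{sec:completion} colors a graph once each vertex has been told which colors it will see, provided that these colors are available almost everywhere. Section~\ref{sec:slack} shows that an assignment can be colored unless it is close to a mixture of the two examples. If private colors make up a noticeable part of the mixture, only the total size of the color classes matters; this is Section~\ref{sec:private}. Otherwise each vertex needs an exact supply of rare colors. Section~\ref{sec:global} provides it by an augmenting path argument, or, when parity is tight, by Galvin's kernel method.

\section{Tools and auxiliary results}

\subsection{Conventions}

Suppose that Theorem~\ref{main} fails for even $n$. Then there is a sequence of $(n,d,\lambda)$-graphs $G=(V,E)$ of even order, with uncolorable lists of size exactly $d$, whose $k$th member has $d/\lambda\ge\log^kn$. Since $\lambda\ge1$, both $d$ and $n$ tend to infinity. We work with this sequence until Section~\ref{sec:proof}.

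Put $\ell=\log n$. A quantity is \emph{negligible}, written $o^*(1)$, if it is $O(\ell^{-K})$ for every $K$. It is \emph{noticeable} if it is at least $\ell^{-K}$ for some $K$. We pass to subsequences freely, so every nonnegative quantity is one or the other. Fixed positive powers of negligible quantities are negligible. By diagonalization, a statement valid for every noticeable value of a parameter is valid for some negligible value. ``Almost all'' means all but a negligible fraction, and $a\ll b$ means $a\le b^{100}$. Inessential roundings are omitted.

A \emph{pair} is a couple $(uv,c)$ with $c\in L(uv)$. It contains the two \emph{slots} $(u,c)$ and $(v,c)$. The edges whose lists contain $c$ form the graph $G_c$, and the \emph{load} of $(v,c)$ is $\deg_{G_c}(v)/d$. In a partial coloring, $(v,c)$ is \emph{occupied} if an edge at $v$ has color $c$, and \emph{free} otherwise. A pair is \emph{available} if its edge is uncolored and its slots are free.

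\subsection{Probabilistic tools}

We use the Chernoff--Hoeffding and matrix Bernstein inequalities \cite{Tropp}, with a union bound, without further comment. To \emph{mark at rate $q$} is to mark objects independently with probability $q$. With probability $1-n^{-\omega(1)}$ the following hold for sets specified before their marks are exposed.
\begin{enumerate}[(M1)]
\item Each of $n^{O(1)}$ sets $T$ has at most $2q|T|+\ell^2$ marked elements.
\item If for each $k\ge1$ we specify $n^{O(k)}$ sets of size $\Omega(k\ell^2/q)$, then all of them have a marked element.
\end{enumerate}

\begin{lemma}\label{nibble}
Let a hypergraph have $n^{O(1)}$ edges, of size at most $5$, with weights $x\ge0$. Suppose that each vertex has total weight at most $1+o^*(1)$, and any two vertices have common weight at most $d^{-1/3}$. Given $n^{O(1)}$ functions $\phi$ from the edges to $[0,5]$, each with $\sum_e x(e)\phi(e)\ge d^{1/20}$, there is a matching $M$ with $\sum_{e\in M}\phi(e)=(1+o^*(1))\sum_e x(e)\phi(e)$ for all of them.
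\end{lemma}
\begin{proof}
Pad the edges with new vertices and keep $e$ with probability $d^{1/100}x(e)$. The degrees are now at most $\Delta=(1+o^*(1))d^{1/100}$ and the codegrees at most $\sqrt\Delta$. The claim is then the theorem of Ehard, Glock and Joos \cite[Theorem 1.2]{EGJ} with $\delta=1/2$.
\end{proof}

\subsection{Expansion and factors}

The expander mixing lemma states that $|e(X,Y)-d|X||Y|/n|\le\lambda\sqrt{|X||Y|}$. Also, at most $(\lambda/\gamma d)^2|X|$ vertices have a number of neighbors in $X$ that differs from $d|X|/n$ by $\gamma d$ or more, and $e(X,V\setminus X)\ge(d-\lambda)|X|(n-|X|)/n$. We refer to all three facts as \emph{mixing}.

\begin{lemma}\label{closure}
Let $\eps$ be negligible and $\eps^2\ge|X|/n+\lambda/d$. There is a set $\bar X\supseteq X$ with $|\bar X|\le(1+2\eps)|X|$, and a \emph{height} $h:V\to\{0,\dots,2\ell\}$ with support $\bar X$, such that every $v\in V$ has at most $\eps d$ neighbors $u\in\bar X$ with $h(u)\ge h(v)$.
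\end{lemma}
\begin{proof}
Sets of size at most $2|X|$ induce average degree at most $2\eps^2d$. Keep adding to $X$ a vertex with more than $\eps d$ neighbors in the current set. Counting edges shows that this stops within $2\eps|X|$ steps. At least half of the vertices of $G[\bar X]$ have degree at most $\eps d$. Give them height $1$, delete them and repeat.
\end{proof}
We call $\bar X$ the \emph{$\eps$-closure} of $X$.

\begin{lemma}\label{bip}
Let $\xi$ be negligible. A balanced bipartite subgraph of $G$ with minimum degree at least $(1/2-\xi)d$ has an $\lfloor r\rfloor$-factor, where $r=d/2-2(\xi d+\lambda)$.
\end{lemma}
\begin{proof}
By the Gale--Ryser criterion (see \cite{FJ}) and symmetry, we need $r(|X|-|Y|)$ edges from $X$ that avoid $Y$, whenever $X,Y$ lie on opposite sides, $|Y|<|X|$ and $|X|+|Y|\le n/2$. By mixing it suffices that $(\xi d+\lambda)|X|\ge(d|X|/n-r)|Y|$. If $|X|\le n/3$, the right side is at most $0$. Otherwise $|Y|\le|X|/2$.
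\end{proof}

Call a graph $H$ on $N\le n$ vertices \emph{$D$-uniform} if its degrees are $(1+o^*(1))D$ and $\|A_H-\frac DNJ\|=o^*(D)$, where $J$ is the all-ones matrix. This survives deleting $o^*(D)$ edges at each vertex. Keeping each edge with probability $q$, where $1/(qD)$ is negligible, gives a $qD$-uniform graph.

\begin{lemma}\label{factor}
Let $H$ be $D$-uniform.
\begin{enumerate}[(i)]
\item There is a linear map $T$ from vertex weights to edge weights with $\sum_{e\ni v}(Tb)(e)=b(v)$ and $\|Tb\|_\infty=O(\ell/D)\|b\|_\infty$.
\item Let $1\le m\le D/3$. If the integers $f(v)=(1+o^*(1))m$ have even sum, then $H$ has an $f$-factor.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the random walk matrix and $\Pi=\lim P^i$. Then $(I+P)^{-1}=\Pi/2+\sum_{i\ge0}(-1)^i(P^i-\Pi)$ has $\infty$-norm $O(\ell)$. Put $z=(I+P)^{-1}(b/\deg)$ and $(Tb)(uv)=z(u)+z(v)$.

By (i), there is a fractional $f$-factor $x$ with all values $(1+o(1))m/D$. Every cut has $x$-weight at least $1$, since a cut with at least two vertices on each side has at least $1.5D$ edges. For disjoint sets $S,S'$ and $U=V(H)\setminus(S\cup S')$, the bound $x\le1/2$ gives
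\[f(S)-f(S')+\sum_{v\in S'}\deg_{H-S}(v)\ge x(E(U,S\cup S')).\]
If $S\cup S'\ne\emptyset$, this is at least the number of components of $H[U]$. So Tutte's $f$-factor condition \cite{LP} holds.
\end{proof}

\subsection{Coloring the edges at a few vertices}

We often consider a bipartite graph whose \emph{rows} are edges at a vertex $v$ and whose \emph{columns} are colors. A \emph{$t$-bundle} is a set of columns that together meet at least $t$ rows. The bundles in a family are always pairwise disjoint. A bundle is \emph{intact} if none of its colors has been used at $v$. Coloring an edge at $v$ spoils at most one bundle.

\begin{lemma}\label{bundles}
Suppose that there are $f$ rows, each of degree at least $k$. Let $1/f\le\mu\le1/8$, and let $h$ columns have degree at least $\mu f$. Then the other columns contain $\lfloor(k-h)/(8\mu)\rfloor$ $\mu f$-bundles. In particular, there are $k$ $(f/8)$-bundles in all.
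\end{lemma}
\begin{proof}
Keep exactly $k'=k-h$ entries of each row in the other columns. Build bundles one column at a time. Suppose that fewer than half of the $fk'$ entries lie in used columns, and that the current bundle meets fewer than $\mu f$ rows. Then some unused nonempty column has at least half of its entries in new rows, and we add it. Each bundle uses fewer than $4\mu f$ entries.
\end{proof}

\begin{lemma}\label{hall}
Suppose that there are $m\le d$ rows and $n^{O(1)}$ columns, and that
\begin{enumerate}[(a)]
\item every row has degree at least $2\zeta m$;
\item any $\zeta m$ rows have at least $\zeta^4m^2$ entries outside any $(1-\zeta)m$ columns;
\item there are $m$ $(2\zeta m)$-bundles.
\end{enumerate}
Then some matching covers the rows. With probability $1-n^{-\omega(1)}$, there is one among entries marked at a rate of at least $\ell^2/(\zeta^4m)$.
\end{lemma}
\begin{proof}
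Suppose that the marked entries of a set $X$ of rows lie in a set $Y$ of fewer than $|X|$ columns. If $|X|\le\zeta m$, then (a) gives $\zeta m|X|$ unmarked entries. If $|X|>\zeta m$ and $|Y|\le(1-\zeta)m$, then (b) gives $\zeta^4m^2$. Otherwise $k=m-|X|+1\le\zeta m$ bundles avoid $Y$, and they have $k\zeta m$ unmarked entries in $X$. Each case contradicts (M2), and is impossible if every entry is marked.
\end{proof}

Let $W$ be an $\eps$-closure. A \emph{sweep} visits its vertices in order of decreasing height and colors all the remaining edges at each. So the rows of $w$ are its uncolored edges to later vertices and to $V\setminus W$.

\begin{lemma}\label{sweep}
Let $\eps\ge d^{-1/10}$ and $\eps\ll\zeta\le1/\ell$. Declare some available pairs \emph{permitted}. Suppose that each $w\in W$ has $m(w)=(1-o^*(1))d$ uncolored edges, and that
\begin{enumerate}[(i)]
\item each row has at least $10\zeta d$ permitted colors, and all but $\zeta^3d$ rows have at least $(1-\zeta^3)d$;
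\item the permitted pairs give $m(w)$ $(10\zeta d)$-bundles.
\end{enumerate}
Then there is a sweep using only permitted pairs, marked at rate $\zeta^{-7}/d$. In each of $n^{O(1)}$ prescribed sets $T$ of slots, at most $\sqrt\eps|T|+\ell^2$ slots $(v,c)$ are occupied during the visit to a neighbor of $v$.
\end{lemma}
\begin{proof}
Expose the marks on the rows of $w$ when $w$ is visited. A slot lies in at most $\eps d$ pairs coming from earlier vertices, so the last claim follows from (M1). When $w$ is visited, it has at least as many intact bundles as uncolored edges. By the last claim, each of them keeps half of its rows. Each row has lost at most $2\eps d$ colors. So Lemma~\ref{hall} applies.
\end{proof}

We call a set of slots \emph{spread} if it meets each prescribed set $T$ in at most $o^*(|T|)+\ell^2$ slots. The prescribed sets will be clear from the context.

\begin{lemma}\label{cover}
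Let $\eps\ge\lambda/d+d^{-1/10}$ be negligible and $\mu$ noticeable. Suppose that some slots and edges are \emph{requested}: at most $\eps d$ at each vertex, and at most $\eps n$ slots of each color. If each request lies in $\mu d$ permitted available pairs, then all requested edges can be colored and all requested slots occupied by such pairs. Each vertex gets at most $\ell^{O(1)}\eps d$ new edges, and a prescribed set $T$ of unrequested slots loses at most $\ell^{O(1)}\sqrt\eps|T|+\ell^2$ free slots.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{closure} to the requested vertices of each color. Treat the edges first. Then treat the slots in order of decreasing height, using only pairs that lead to lower vertices. For each request, mark its pairs at rate $\ell^3/(\mu d)$ and use a marked available one. The stated bounds follow from (M1). They keep half of the pairs of each unmet request available, so (M2) supplies a marked one.
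\end{proof}

\section{Completion}\label{sec:completion}

\begin{proposition}\label{completion}
Let $H\subseteq G$ be $D$-uniform, with $D/d$ noticeable, and let $\Gamma$ be a set of $(1+o^*(1))D$ colors. Give each vertex a \emph{palette} $P(v)\subseteq\Gamma$ of size $\deg_H(v)$. Call $(uv,c)$ \emph{usable} if $uv\in E(H)$ and $c\in L(uv)\cap P(u)\cap P(v)$. Suppose that every edge of $H$ and every palette slot lies in $(1-o^*(1))D$ usable pairs, and that every color is in an even number of palettes. Then $H$ can be properly colored by usable pairs.
\end{proposition}
\begin{proof}
Let the negligible quantity $\alpha\ge d^{-1/100}$ bound $\lambda/d$ and all the relative errors. Discard colors that are in no palette. By uniformity, each other color is missing from an $O(\alpha)$ fraction of the palettes. Put $r=\alpha^{-1/100}$ and $\rho=\alpha^{1/10}$, and split $\Gamma$ into groups $C_1,\dots,C_t$ of sizes $r_j\in\{r,r+1\}$.

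\step{Step 1: equalizing each group.} Request each palette slot $(v,c)$ with $c\in C_j\not\subseteq P(v)$, and apply Lemma~\ref{cover}. Update the palettes and let $I_j=\{v:C_j\subseteq P(v)\}$. Each vertex misses at most $\alpha^{0.4}t$ of these sets. Each vertex with a color of $C_j$ left has at most $\alpha^{0.4}D$ edges that lead outside $I_j$ or lack a color of $C_j$.

Form $U_j$ by deleting each vertex of $I_j$ with probability $\rho$, and one more, different for different $j$, if needed to make $|U_j|$ even. For $c\in C_j$, the set $Y_c=\{v\notin U_j:c\in P(v)\}$ has even size and induces a $\rho D$-uniform graph of uncolored edges in $H\cap G_c$. An edge lies in at most $2\rho^2D$ of these graphs. Give it to at most one of them, to each with probability $1/(2\rho^2D)$. By Lemma~\ref{factor}, each $Y_c$ now has a perfect matching, and we color it $c$.

The remaining graph is $D$-uniform, and $v$ has degree $\sum_{j:v\in U_j}r_j$ in it. Say that an edge $e$ \emph{fits} $j$ if $e\subseteq U_j$ and $C_j\subseteq L(e)$. Each edge fits all but $O(\rho t)$ groups, and all but $O(\rho D)$ edges at each $v\in U_j$ fit $j$. We will split the edges into $r_j$-regular graphs $H_j$ on $U_j$, each made of edges that fit $j$.

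\step{Step 2: a fractional splitting.} Place each edge at random in at most one of the following graphs. It goes to $H_j^0$ with probability $0.99/t$ if it fits $j$. It goes to $R_j$ with probability $r^{-1/2}/t$ if it fits $j$ and a later group. The other edges form a $(D/100)$-uniform graph $H^*$. The graph $H_j^0$ is $0.99r$-uniform on $U_j$. For $j<t$, the graph $R_j$ is $\sqrt r$-uniform on $U_j'=U_j\cap\bigcup_{i>j}U_i$.

Assign $H_j^0$ to group $j$. Assign $1/4$ of each edge of $R_j$ to $j$ and $3/4$ to the next group that it fits. Share each edge of $H^*$ equally among the groups that it fits. Let $b_j(v)$ be the desired degree of $v$ in group $j$ minus its fractional degree. Then $b_j(v)=o^*(r)$ and $\sum_jb_j=0$.

Add $Tb_j$ to the shares of group $j$, with $T$ given by Lemma~\ref{factor} for $H^*$. By linearity, the shares of each edge still sum to $1$. On each edge, move the shares of groups that it does not fit evenly to those that it fits. The maximum error has now been multiplied by $O(\rho\ell)$. Iterating gives an exact fractional splitting. Its shares are nonnegative, since each changes by $o(1/t)$ in total.

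\step{Step 3: rounding.} We round the shares on $H^*$ by the method of Beck and Fiala \cite{BF}. Consider the total share at a vertex over a dyadic interval of groups. Each share occurs in at most $\Lambda=O(\ell)$ such totals. Preserve the sum on each edge, and each total that has more than $2\Lambda$ fractional terms. There are fewer such constraints than fractional shares, so we can always make another share integral. In the end, the total at each vertex over groups $1,\dots,j$ has changed by $O(\ell^2)$.

Now treat $j=1,\dots,t$ in turn, assuming that earlier groups have the right degrees. At each $v\in U_j$, at most $\ell^2$ edges of earlier graphs $R_i$ have their next group after $j$: such an edge does not fit $j$ and determines $i$, so their expected number is $O(\rho\sqrt r)$. Hence each $v\in U_j'$ needs $\deg_{R_j}(v)/4+O(\ell^2)$ more edges in group $j$. A vertex of $U_j\setminus U_j'$ needs none, as all its edges have been placed. The needs have even sum because $|U_j|$ is even. Meet them from $R_j$ by Lemma~\ref{factor}, and send each other edge of $R_j$ to its next group.

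Each $H_j$ differs from $H_j^0$ by a graph of maximum degree at most $0.02r$. So its nontrivial eigenvalues are at most $r_j/12$ in absolute value, and Theorem~\ref{known} colors it from $C_j$.
\end{proof}

\section{Lists with slack}\label{sec:slack}

A vertex is \emph{$\theta$-loose} if at most $(1-\theta)d$ of its slots have load at least $1-\theta$. The lists \emph{have slack} if there are a noticeable $\beta$, a set $U$ of $\beta n$ vertices and weights $x\in[\frac1{2d},\frac2d]$ on the pairs with the following properties. Each edge has total weight $1$. Each slot has total weight at most $1$, and at most $1-\beta$ if it is at a vertex of $U$. Finally, $x=1/d$ on every edge with an end that is not $\beta$-loose.

\begin{proposition}\label{slack}
If the lists have slack, then $G$ can be colored.
\end{proposition}
\begin{proof}
We may assume that $\beta\le1/10$. After averaging $x$ with the constant $1/d$, we have $x=(1\pm\beta/100)/d$, and slots at $U$ have weight at most $1-2\pi$, where $\pi=\beta^2/200$. Put $\zeta=\pi/1000$, $\tau=(\zeta/\ell)^{100}$, $\rho=\tau^{100}$ and $\sigma=\rho^2$. All of these are noticeable.

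\step{Step 1: preparation.} Let $W$ be a closure of the negligible set of vertices with fewer than $\beta d/2$ neighbors in $U$. Remove $W$ from $U$, and call the vertices outside $U\cup W$ \emph{outer}. A slot at an outer vertex $v$ is \emph{full} if its weight is at least $1-\tau$. Let $v$ have $d-k(v)$ full slots, and call $v$ \emph{tight} if $k(v)<\tau d$. Then $x=1/d$ at each tight vertex.

If $v$ is tight and $k=k(v)\ge1$, \emph{choose} on each edge at $v$ some $k$ pairs whose slots at $v$ are not full. If moreover $k\le d^{1/10}$, call $v$ \emph{delicate}. A slot at a delicate vertex is \emph{heavy} if it lies in $\sqrt d$ chosen pairs. There are at most $d^{0.6}$ heavy slots at $v$, and we add all their pairs to the chosen ones.

At a tight vertex, at most $2\sqrt\tau d$ edges have more than $\sqrt\tau d$ colors that are not full there. Exclude these edges. Put each other edge from an outer vertex to $U$ into a graph $R$ with probability $\rho$. The degree $m=m(v)$ of an outer vertex in $R$ lies between $\rho\beta d/3$ and $2\rho d$. Each full slot has weight at least $\rho\beta/5$ on $R$, and at least $(1-\zeta/10)m/d$ if its vertex is tight. At each tight vertex fix $d$ $(m/8)$-bundles on its $R$-edges. Then sweep $W$ by Lemma~\ref{sweep}.

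\step{Step 2: reserves.} Independently, reserve each slot as \emph{red} with probability $\sigma$. As a disjoint event, reserve it as \emph{blue} with probability $\pi$ if it is at $U$, and with probability $\tau/2$ if it is a non-full slot at an outer vertex with $k\ge\rho^{-1/2}$. Give weight $0$ to pairs that are unavailable, lie on $R$ or contain a reserved slot. Divide each other weight by the probability that both slots are unreserved. Every uncolored edge outside $R$ now has weight $1+o^*(1)$, and every slot has weight at most $1$.

\step{Step 3: delicate vertices.} At a delicate vertex $v$, group the slots into classes whose chosen pairs have total weight at most $1$, with at most one class of weight below $1/2$. Ignore that class if its weight is below $\sigma$. Select each class with probability equal to its weight, in such a way that the number selected is the floor or the ceiling of its mean. Do this independently at different vertices. Divide the weights of chosen pairs in a selected class by its probability, and set those in unselected classes to $0$. Only $O(d^{0.6})$ pairs on each edge are affected. So, by concentration, each selected class ends with weight $1+o^*(1)$. Each edge changes its weight by $o^*(1)$, and so does each slot, except for the heavy slots in these classes.

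\step{Step 4: coloring outside $R$.} Represent a pair by the set consisting of its edge, its slots, and the selected classes in which it is a chosen pair. Omit a heavy slot if its class is present. Lemma~\ref{nibble} applies to this hypergraph, and a matching in it is a partial coloring. We use the lemma to control all the counts below. It leaves $o^*(d)$ uncolored edges outside $R$ at each vertex. Color these greedily, using the at least $\sigma^2d/2$ colors of each edge that are red at both ends.

Let $vu\in R$ with $v$ tight. Counting the occupied full slots at $v$ shows that $vu$ has at least $(1-\zeta/2)m$ available colors that are full at $v$. At least $\pi m/4$ of them are blue at $u$. Also, for each $u\in U$ and each color $c$, at most $2\tau\rho d$ tight $R$-neighbors of $u$ have a free full slot of color $c$.

If $j$ non-full slots at $v$ are occupied, then $m-k+j$ full slots are free. Call a tight vertex \emph{needy} if $k\ge\rho^{-1/2}$ and $j<(1-\rho^{1/5})k$, or if $k<\rho^{-1/2}$ and $j<k$. We claim that each $u\in U$ has at most $\tau\rho d$ needy $R$-neighbors.

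Suppose that the sweep occupied $j_0$ non-full slots at $v$. Its chosen pairs originally had weight at least $k$. After Step 2 they have weight at least $(1-3\rho)k-j_0$, less a further $\ell\sqrt k$ from the reservations at $v$ if $k\ge\rho^{-1/2}$. So no vertex with $k>d^{1/10}$ is needy. If $k<\rho^{-1/2}$, then by Markov's inequality the red slots at $v$ cost more than a $\rho$ fraction of the weight with probability at most $\rho$. Hence at least $k-j_0$ classes are selected, except with probability $O(\sqrt\rho)$, and the relevant choices at different vertices are independent. Finally, give each selected class at a delicate $R$-neighbor $v$ of $u$ the value $1/(\text{number selected at }v)$. Lemma~\ref{nibble} shows that all but $o^*(d)$ of these neighbors leave less than a $\rho$ fraction of their selected classes unused. The claim follows.

\step{Step 5: coloring $R$.} At a tight vertex $v$, permit the available pairs on $R$ that are blue at $U$ and full or blue at $v$. If $v$ is needy, drop the condition at $v$. Each slot at $U$ lies in at most $4\tau\rho d$ permitted pairs.

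The hypotheses of Lemma~\ref{hall} hold at $v$ with room to spare. We have already seen (a). For (b), by a union bound over $2^{O(d)}$ choices, any set of rows and full colors that contains $\zeta^2m^2/4$ pairs has a $\pi/2$ fraction of them blue at $U$. For (c), a needy vertex has $m$ intact bundles from Step 1. Any other vertex uses its free full slots. If these are too few, each row has $\tau k/5>\rho^{1/5}k$ available colors that are blue at $v$, and Lemma~\ref{bundles} supplies the rest. Each bundle keeps a $\pi/2$ fraction of its rows when restricted to pairs blue at $U$.

Treat the tight vertices in turn, marking at rate $\ell^3/(\zeta^4m)$. By (M1), earlier choices destroy at most a $\zeta^{10}$ fraction of any row or bundle, so Lemma~\ref{hall} still applies. Every other edge of $R$ has $\tau^2\pi d/4>10\rho d$ colors that are blue at both ends, and is colored greedily.
\end{proof}

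\begin{proposition}\label{structure}
Suppose that the lists have slack along no subsequence. Then there is a set $\Gamma$ of $g\le d$ \emph{global} colors, each on almost all edges, such that one of the following holds.
\begin{enumerate}
\item[(G)] $g=(1-o^*(1))d$.
\item[(P)] With $p=(d-g)/2$, the ratio $p/d$ is noticeable. There is a set of \emph{private} slots, of load $1-o^*(1)$ and with colors outside $\Gamma$, containing $o^*(n)$ slots of each color and $p+o^*(d)$ slots at almost every vertex.
\end{enumerate}
\end{proposition}
\begin{proof}
Given $\theta$, call a slot \emph{full} if its load is at least $1-\theta$, and let $X_c$ be the set of vertices at which $c$ is full. Suppose first that for every noticeable $\theta$ only $o^*(n)$ vertices are $\theta$-loose. The same then holds for some negligible $\theta$. So $\sum|X_c|=(1+o^*(1))nd$ and almost all pairs have two full slots. By mixing, $\sum|X_c|(n-|X_c|)=o^*(n^2d)$, which gives (G).

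Otherwise, fix a noticeable $\theta_0$ for which the set $N$ of $\theta_0$-loose vertices has noticeable density. Let $\theta\le\theta_0$ be noticeable, and consider two types of configuration in $G[N]$.
\begin{enumerate}[(1)]
\item A pair $(u'u,c)$ with no full slot.
\item A walk $u'uvw$, a color $c$ on all three edges and a color $c'$ on the last two, such that $(u',c)$, $(u,c')$ and $(w,c)$ are not full.
\end{enumerate}
Each gives a change of weights. On $u'u$, subtract $1/d$ from every color and add $1$ to $c$. For type (2), also move a unit from $c$ to $c'$ on $uv$, and from $c'$ to $c$ on $vw$. Edge totals are preserved, and the only effect on full slots is the subtraction on $u'u$ and a possible decrease at $w$.

Start from the constant $1/d$ and add all changes of one type, scaled by $\theta/(100d)$ for type (1) and by $\theta/(100d^4)$ for type (2). Non-full slots keep weight at most $1-\theta/2$. Suppose that the number of configurations is a noticeable fraction of $nd^2$ or $nd^5$, respectively. Then at a noticeable fraction of the vertices, a noticeable fraction of the edges undergo a noticeable total subtraction. A full slot at such a vertex either misses half of these edges or loses noticeable weight, so the lists have slack. Hence both fractions are negligible. By diagonalization we may now take $\theta$ negligible.

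Let $a_c=|X_c\cap N|/|N|$. Suppose that $\gamma d$ colors have $\gamma\le a_c\le1-\gamma$, with $\gamma$ noticeable. By mixing, for each such $c$ a noticeable fraction of all edges $uv$ lie in $G_c[X_c\cap N]$, with noticeably many choices of $u',w\in N\setminus X_c$. Every edge at $u\in N$ has $\theta_0d$ colors $c'$ that are not full at $u$. Since type (1) is rare, on almost all edges $uv$ of $G[N]$ half of these are full at $v$, and hence lie on almost all edges $vw$. This gives too many configurations of type (2).

So, for some negligible $\gamma$, all but $\gamma d$ colors lie in $\Gamma=\{c:a_c>1-\gamma\}$ or have $a_c<\gamma$. Call the full slots in $N$ of the latter colors private, and let $v$ have $p(v)$ of them. By mixing and the rarity of type (1), almost all edges $uv$ of $G[N]$ satisfy $g+p(u)+p(v)=d+o^*(d)$. A set of noticeable density spans a noticeable fraction of the edges. Therefore $p(v)=p+o^*(d)$ for almost all $v\in N$, and looseness gives $p\ge\theta_0d/2$.

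It remains to arrange that $N$ contains almost all vertices. Let $Y_c$ be the set of vertices where $c$ has load at least $1/2$. If $a_c<\gamma$, then $e(X_c\cap N,Y_c)\le(\gamma d+\lambda)|Y_c|$, and $\sum|Y_c|\le2nd$. So almost every vertex has $pd|N|/(2n)$ pairs in slots of load below $1/2$. It is therefore $\theta_1$-loose for a fixed noticeable $\theta_1$. Repeat the argument with $\theta_1$ in place of $\theta_0$.
\end{proof}

\section{Many private colors}\label{sec:private}

\begin{proposition}\label{private}
In case (P), $G$ can be colored.
\end{proposition}
\begin{proof}
Let the negligible $\eta\ge d^{-1/100}$ bound $\lambda/d$ and the errors in (P). Take negligible parameters $\eta\ll\eta_1\ll\eta_2\ll\delta$, and put $\eps=\eta^{1/5}$. All but $O(\eta)nd^2$ pairs have a global color or a private slot. So the non-global colors that are on at least $\eta_1|E|$ edges have $O(\eta)nd^2$ pairs in total. Add to $\Gamma$ those that are on $(1-\eta_1)|E|$ edges, and call the others \emph{big}. The remaining non-global colors are \emph{small}. Update $g$ and $p$. Let $p\ge\beta d$ with $\beta$ noticeable, and put $\mu=\beta^2\ell^{-5}$.

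\step{Step 1: obligations.} For a small color $c$, let $X_c$ minimize $|X|+e(G_c-X)/(\mu d)$, and call the slots $(v,c)$ with $v\in X_c$ \emph{owners}. An owner has at least $\mu d$ pairs to non-owners, and a non-owner has at most $\mu d$. Also $|X_c|\le\eta_1n/\mu$. Let $a(v)\le d/\mu$ be the number of owners at $v$, and let $\bar a(v)$ be the average of $a$ over its neighbors. A global slot is \emph{thin} if its load is below $\mu$. The \emph{obligations} are the owners and the global slots that are not thin.

For small $c$, let $Z_c$ be the $\eta_2$-closure of the owners with fewer than $(1-\eta_2)d$ pairs to non-owners, together with all vertices that have $\eta_2d$ neighbors in $X_c$. For global $c$, take the $\eta_2$-closure of the vertices of load below $1-\eta_2$. Call a pair \emph{standard} if it is global, or joins an owner to a non-owner with both outside $Z_c$.

By mixing, only $O(\eta)nd$ slots have $\eta_2d/2$ neighbors in the corresponding $X_c$. All other private slots of small colors are owners, and so only $O(\eta/\mu)nd$ owners are not private. It follows that $\sum|Z_c|\le\eta^{0.9}nd$, and at most $\eta^{0.8}nd^2$ pairs are not standard. Let $W$ be the $\eps$-closure of the vertices that lie in $\eta_2d$ sets $Z_c$, or have $|a(v)-p|>\eta_2d$, or meet $\eta_2d^2$ non-standard pairs. Then $|W|\le\sqrt\eta\,n$.

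\step{Step 2: profitable vertices.} A pair $(wu,c)$ is \emph{cheap} for $w$ if $(u,c)$ is not an owner. The row $wu$ has at least $d-a(u)$ cheap pairs. Call $w$ \emph{profitable} if any fewer than $d-\bar a(w)+\delta d$ rows and columns leave $\delta^2d^2$ cheap pairs uncovered. The set $Y_0$ of profitable vertices lies in $W$, since elsewhere the global and owner columns cover almost all cheap pairs.

Suppose that $w$ is not profitable, as witnessed by rows $X$ and columns $Z$, and that all but $\delta d$ of its neighbors have $a(u)\ge\beta d/2$. Then $\sum_{wu\notin X}(d-a(u))\le d|Z|+\delta^2d^2$, which gives $\sum_{wu\in X}a(u)\le2\delta d^2$. Hence $|X|\le5\delta d/\beta$. There are at least $d(d-\bar a(w))$ cheap pairs, so up to $O(\delta d^2/\beta)$ exceptions they are exactly the entries of completely filled columns $Z$. Write $\delta'=\delta^{1/3}$. We conclude that $w$ is \emph{quiet}, meaning:
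\begin{itemize}
\item it has $d-\bar a(w)\pm\delta'd$ obligations;
\item all but $\delta'd$ of them have $(1-\delta')d$ cheap pairs;
\item at most $\delta'd^2$ cheap pairs lie in its other slots.
\end{itemize}

Let $Y_1\subseteq W$ be the set of vertices with at least $\delta'd$ thin slots, and put $y=|Y_0|+|Y_1|$. For $1\le i\le\ell$, let $A_i=\{v:|a(v)-p|>4i\delta'd\}\subseteq W$. By the first property of quiet vertices, every vertex of $A_{i+1}\setminus(Y_0\cup Y_1)$ has $\delta d$ neighbors in $A_i$. Mixing gives $|A_{i+1}|\le y+\eps|A_i|$, so $|A_\ell|\le2y$. Let $Y\subseteq W$ be the $\eps$-closure of $Y_0$ and the vertices with $\delta d$ neighbors in $A_\ell$. Then $|Y\setminus Y_0|=O(\eps y)$. Every vertex of $V'=V\setminus Y$ is quiet and has $a(v),\bar a(v)\ge p-o^*(d)$.

Sweep $Y$ as in Lemma~\ref{sweep}, with $\zeta=\delta/1000$ and one change. At each $w\in Y_0$, set aside $\delta d/10$ rows and fix $d$ bundles on them. When $w$ is visited, first use a maximum matching of marked cheap pairs in the other rows. By K\"onig's theorem and (M2), it has size at least $d-\bar a(w)+\delta d/2$. If $m$ rows remain, each has $m-\eps d$ available colors, and $m$ bundles are intact. So Lemma~\ref{hall} finishes $w$. The visit occupies at most $\bar a(w)-\delta d/2$ owners at other vertices.

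\step{Step 3: counting.} Let $a'$ be the number of free owners in $V'$. For global $c$, let $t_c$ be the number of thin slots in $V'$, and put $\nu_c=\lfloor(n-2|Y|-t_c)/2\rfloor$. We define \emph{residual} pairs on each edge $uv$ of $G[V']$. If it has $a(u)+a(v)+j$ small colors with $j>0$, take $j$ small pairs containing no owner. Also take each global pair that contains a thin slot and has $t_c=1$. An edge has at most $(1-\beta)d$ residual pairs, and a slot at most $\mu d$. Let there be $Qd$ of them. We claim that
\begin{equation}\label{count}
a'+\sum_{c\in\Gamma}\nu_c+\sum_{c\text{ big}}\frac{e(G_c)}d+Q\ \ge\ \sum_c\frac{e(G_c[V'])}d=e(G[V']).
\end{equation}
Ignore the residual pairs on both sides. The small colors contribute at most $\sum_{u\in V'}a(u)(1-\deg_Y(u)/d)$ to the right. By Step 2, $a'$ exceeds this by at least
\[\delta d|Y_0|/2-d|Y\setminus Y_0|-O(\eps d|Y|/\mu).\]
For global colors, note that $e(G[V'])/d=n/2-|Y|+e(G[Y])/d$. So a color with $t_c\le1$ contributes at most $\nu_c+O(\eps|Y|)$. If $t_c\ge2$, mixing shows that $c$ misses $(1-2\mu)dt_c$ edges of $G[V']$, so it contributes at most $\nu_c-t_c/4+O(\eps|Y|)$. These terms $t_c/4$ sum to at least $(\delta'd|Y_1\setminus Y|-d)/4$. If $|Y_1|\ge\eps^{-1/2}$, the gains together exceed the losses. If $|Y_1|<\eps^{-1/2}$, then either $Y_0\ne\emptyset$ and its gain alone does, or $Y=\emptyset$ and there is no loss. This proves \eqref{count}.

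Mark residual pairs at rate $\ell^3/(\beta d)$, and extend the coloring by a maximal set $N$ of marked ones. By Chernoff's bound, the sweep of $Y$ made at most $(o^*(Q)+\mu\ell^2)d$ residual pairs unavailable. Each member of $N$ does so for at most $(1-\beta+2\mu)d$ more. By (M2), applied to all possible $N$, at most $(|N|+1)\beta d/\ell$ remain. Hence $|N|\ge Q-1/2$. By (M1) and quietness, $N$ has maximum degree $o^*(d)$, and it occupies at most $O(\beta|T|/\ell^2)+2\ell^2$ slots of a prescribed set $T$.

\step{Step 4: the exceptional obligations.} From now on we never use a pair containing two owners. Sweep $W\setminus Y$ under this restriction, with $\zeta=\mu/100$. Quietness gives condition (i) of Lemma~\ref{sweep}. For (ii), use the owners at $w$ and $d-a(w)$ bundles among its other colors.

We also occupy all obligations at $w$. There are at most $(1-\beta/2)d$ of them. When $w$ is visited, each free one has $\mu d/2$ available permitted pairs, and all but $\delta'd$ have $(1-\beta/10)d$. So by (M2) they satisfy Hall's condition in the marked pairs. By the Mendelsohn--Dulmage theorem \cite{LP}, if a set of rows and a set of columns can each be covered by a matching, then one matching covers both.

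Next apply Lemma~\ref{cover} outside $W$, without using big colors. Request all free obligations $(v,c)$ with $v\in Z_c$, and all uncolored edges with more than $\sqrt{\eta_2}d$ non-standard pairs.

Finally, give each big color $c$ in turn a matching of size $\lceil e(G_c)/d\rceil$. All but $\eta^{1/3}nd$ of its pairs are available, so it suffices to show that the graph $F$ of these has a matching of size $e(F)/d+\eta_1^3n$. By the Tutte--Berge formula, its matching number is $|S|+\sum\lfloor|K|/2\rfloor$ for some $S$, the sum being over the components $K$ of $F-S$. Also $e(F)\le d|S|-e(G[S])+\sum e(G[K])$. If the claim fails, mixing gives $|S|=O(\eta_1^{3/2}n)$. It also shows that either the nontrivial components have $O(\eta_1^3n)$ vertices in total, or one component contains all but $O(\eta_1^3n)$ vertices. In the first case $c$ is not big. In the second, $F$ has a matching of size $n/2-O(\eta_1^3n)$, which is enough.

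\step{Step 5: the rest.} The uncolored graph $H$ on $V\setminus W$ is $d$-uniform. Let $p(v)=p+o^*(d)$ count the free owners at $v$, and let $P(v)$ be the set of colors of its free global obligations. If a color is in an odd number of these palettes, delete it from one, using different vertices for different colors. Each small-colored edge of $G[V']$ has used at most one owner, and those in $N$ have used none. Each global edge of $N$ raises its color's count from $\nu_c$ to $\nu_c+1$. So \eqref{count} and integrality give
\begin{equation}\label{enough}
\sum_vp(v)+\frac12\sum_v|P(v)|\ge e(H).
\end{equation}

We first use up the palettes. If $g=o^*(d)$, take a perfect matching for each color in turn by Lemma~\ref{factor}. Otherwise, keep each edge with probability $(1-\xi)g/d$, for a sufficiently large negligible $\xi$. Raise the degrees to exactly $|P(v)|$ by Lemma~\ref{factor}, and apply Proposition~\ref{completion}.

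The remaining graph $H'$ is $2p$-uniform, and $e(H')\le\sum p(v)$ by \eqref{enough}. By uniformity, a set $S$ of at most half of its vertices spans at most $\sum_{S}p(v)$ edges and meets at least that many. Hence every set $S$ spans at most $\sum_Sp(v)$ edges. By Hall's theorem, $H'$ has an orientation with out-degrees at most $p(v)$.

Color the out-edges of each $v$ with standard pairs containing its owners, adding dummy rows to make $p(v)$ in all. Each row misses $o^*(d)$ of these columns, and each column misses at most $\beta d/10$ rows. A slot at the other end lies in at most $\eta_2d$ such pairs. So if we mark at rate $\ell^3/p$, the occupied slots at other ends are spread, and Lemma~\ref{hall} applies at each vertex in turn.
\end{proof}

\section{Almost all colors global}\label{sec:global}

\begin{proposition}\label{global}
In case (G), $G$ can be colored.
\end{proposition}

Fix a large constant $K$ and put $\theta=\ell^{-K}$. We will find a partial coloring, a set $W$ of $o^*(n)$ vertices, and palettes $P(v)\subseteq\Gamma$ of free colors for $v\notin W$, such that:
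\begin{enumerate}[(T1)]
\item all edges at $W$, and $O(\theta d)$ edges at each other vertex, are colored;
\item each palette slot lies in $(1-O(\theta))d$ usable pairs of the uncolored graph;
\item $|P(v)|$ is the number of uncolored edges at $v$, and each color is in an even number of palettes.
\end{enumerate}
This suffices. By diagonalization we get the same with $\theta$ negligible. At most $O(\theta^{2/3}d)$ uncolored edges at each vertex have $\theta^{1/3}d$ non-global colors. Color these greedily with non-global colors, and for each delete a random common color from the palettes of its ends. The deleted slots are spread, so Proposition~\ref{completion} applies.

\subsection{Meeting demands exactly}

In the next lemma, $(A,B)$ is a balanced partition of $V$, and a \emph{head slot} is a slot at $B$. The potential in the proof is the usual exponential one from packing problems; see \cite{PST}.

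\begin{lemma}\label{flow}
Let $\kappa\ge\lambda/d+d^{-1/10}$ be negligible, and let $H\subseteq G[A,B]$ be spanning with minimum degree at least $(1/2-5\kappa)d$. Give its edges lists of size at most $\kappa d$, and let $k(v)\le k^+(v)\le\kappa d$ $(v\in A)$ and $m\ge\sum k(v)$ be integers. Suppose that in every regular spanning subgraph $F$ of degree at least $(1/2-25\kappa)d$, the average list size at each $v\in A$ lies in $[k(v),k^+(v)]$, and these averages sum to at least $m$.

Then there is a proper coloring of $m$ edges from these lists, with between $k(v)$ and $k^+(v)$ edges at each $v\in A$. In each of $n^{O(1)}$ prescribed sets $T$ of head slots it occupies at most $(1+o^*(1))y(T)+\ell^2\sqrt d$ slots. Here $y(T)$ is $2/d$ times the number of listed pairs with head slot in $T$.
\end{lemma}
\begin{proof}
Include among the sets $T$ the set of all slots at each $u\in B$. Call a coloring $M$ \emph{valid} if its degrees in $A$ lie in $[0,k]$ when $|M|\le\sum k(v)$, and in $[k,k^+]$ otherwise. Let $\alpha=d^{-1/2}$ and $\gamma=e^\alpha/(1-50\kappa)$. Writing $M(T)$ for the number of occupied slots in $T$, put
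\[x_T=\alpha(M(T)-\gamma y(T)),\qquad\Phi(M)=\sum_Te^{x_T}.\]

\emph{Claim.} Let $M$ be valid with $|M|\le m$ and $\Phi(M)\le e^{\ell^2}$.
\begin{enumerate}[(i)]
\item If $|M|<m$, some valid coloring occupies the head slots of $M$ and one more.
\item Let $S\subseteq Q$ be sets of head slots, with $S$ occupied and $|S|>y(Q)/(1-50\kappa)$. Then some valid coloring occupies the head slots of $M$, except that one slot of $S$ is replaced by a slot outside $Q$.
\end{enumerate}

View $M$ as an integral flow from a source through vertices $v\in A$ and slots $(v,c)$ to head slots. The source arcs carry the degree bounds for the target size, and all other arcs have capacity $1$. Grow a maximal search forest in the residual network, rooted at the source for (i) and at $S$ for (ii). A new pair may be traversed only if its edge is uncolored and does not already occur on the path from the root. Switching along any forest path to a free head slot then gives a valid coloring.

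Call an uncolored edge $vu$ \emph{blocked} if it occurs on the forest path to some slot at $v\in A$. At most $\deg_M(u)$ edges are blocked at $u\in B$, since each enters its own occupied slot. At most $\deg_M(v)+1$ are blocked at $v$. Indeed, a path can return to the set consisting of $v$ and its slots only at $v$ or at an occupied slot, and each point of return determines the last edge by which the path left.

All degrees of $M$ are at most $2\kappa d$. So by Lemma~\ref{bip}, some $F$ as in the statement avoids the colored and the blocked edges. Put weight $1/\deg F$ on its pairs. Scaling down at each vertex of $A$ gives a fractional flow $f$ within the degree bounds, of value $|M|+1$ for (i) and $|M|$ for (ii). By maximality of the forest, the net flow of $f-M$ out of its node set is at most $0$. Occupied head slots contribute nonnegatively to this. In (i) the source contributes $1$, so the forest contains a free head slot. In (ii) the slots of $Q$ contribute at least $|S|-f(Q)>0$, so it contains a free head slot outside $Q$. This proves the claim.

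Now let $M$ also minimize $\Phi$ among valid colorings of its size. Put $\pi(s)=\sum_{T\ni s}e^{x_T}$. Replacing $s$ by $s'$ decreases $\Phi$ if $\pi(s')<e^{-\alpha}\pi(s)$. So by (ii), for every $t>0$, at most $y(\{\pi\ge e^{-\alpha}t\})/(1-50\kappa)$ occupied slots have $\pi>t$. Integrating over $t$ gives $\sum_Tx_Te^{x_T}\le0$. Since $xe^x\ge e^x-1$, the value $\Phi(M)$ is at most the number of sets $T$. An application of (i) multiplies $\Phi$ by at most $e^\alpha$. Induction on the size completes the proof.
\end{proof}

\subsection{The main construction}\label{sec:construction}

Let the negligible $\eta\ge d^{-1/100}$ bound $\lambda/d$ and the errors in (G). For $c\in\Gamma$, let $D_c$ be the set of vertices where $c$ has load below $1-\theta$. Call these slots \emph{deficient}, and put $\iota=\sum|D_c|$. We may assume that
\begin{equation}\label{even}
\max_c|D_c|\le\iota/(\eta^{1/20}d).
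\end{equation}
Indeed, while this fails, remove from $\Gamma$ the colors with $|D_c|$ at least half of the maximum. There are at most $2\eta^{1/20}d$ of them, and there are at most $2\ell$ rounds. Put $s=d-|\Gamma|$. We distinguish two cases.
\begin{itemize}
\item \emph{Case A:} $d/\iota$ is negligible. Put $\kappa=\max\{\eta^{1/30},\sqrt{d/\iota}\}$.
\item \emph{Case B:} $\iota\le Md$ with $1\le M=\ell^{O(1)}$. Then $|D_c|\le\sqrt d$. Enlarge $\eta$ so that $s\le\eta d$, and put $\kappa=\eta^{1/30}$.
\end{itemize}
Put $\eps=\eta^{0.4}$ and $\gamma=\ell^{-2}$. Let $Z_c$ be the $\eps$-closure of $D_c$, and let $W$ be the $\eps$-closure of the vertices in at least $\eta^{0.1}d$ sets $Z_c$. Then $|W|=O(\iota/(\eta^{0.1}d))$. For $v\notin W$, let $C(v)=\{c\in\Gamma:v\notin Z_c\}$ and $k(v)=d-|C(v)|\le\kappa d$. Take a random balanced partition $(A,B)$. An \emph{arc} is a crossing edge with a direction.

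\step{Step 1: lists on arcs.} For $v\notin W$, the \emph{bonus} of the arc $v\to u$ is the number of colors $c\in C(v)\setminus L(vu)$ with $u\in D_c$, truncated at $\kappa d$. In Case B we set it to $0$ if $u\in W$. Give the arc a list of $k(v)+\text{bonus}$ colors from $L(vu)\setminus C(v)$.

Treat $W$ in order of increasing height. A slot at $u$ is \emph{hard} if its color is on more than $(1-\gamma)d/2$ arcs into $u$ from vertices that are lower than $u$ or outside $W$. For $w\in W$, take as rows its arcs to lower vertices, and use only pairs whose other slot is not hard. Suppose that the ends of these rows have at most $R$ hard slots each, and that $h$ columns meet a $\gamma$ fraction of the rows. If $d-h\ge R/(1-8\gamma)$, then Lemma~\ref{bundles} gives $d$ bundles in all, and we put $k(w)=0$. Otherwise take these $h$ columns as the bundles, put $k(w)=\max\{d-h,0\}$, and give each arc from $w$ a list of $k(w)$ of its other colors.

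In both cases $w$ has $d-k(w)$ \emph{original} $(\gamma d/3)$-bundles. List sizes grow by a factor of at most $1+10\gamma$ with each height, so they never exceed $3\kappa d$.

\step{Step 2: coloring arcs.} Apply Lemma~\ref{flow}, with $4\kappa$ for $\kappa$, from $A$ to $B$, and then from $B$ to $A$ on the unused edges. Take $k^+=k$ on $W$. Elsewhere take $k^+=k+3\eps d$ in Case A and $k^+=k+3M$ in Case B. Take $m$ as large as the hypothesis allows. Call the arcs at a vertex beyond the first $k(v)$ its \emph{surplus}.

Each slot is now the tail of at most one colored arc and the head of at most one. Each vertex meets $o^*(d)$ colored arcs. By the last part of the lemma, every original bundle has $\gamma^2d/20$ pairs on different unused edges whose other slots are not heads. Also, for each vertex and each global $c$, only $o^*(d)$ of its neighbors outside $Z_c\cup W$ are heads in color $c$.

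\step{Step 3: protecting $W$.} Treat $W$ again in order of increasing height. Now the rows of $w$ are its unused edges to lower vertices. Call a pair \emph{clean} if its color is on no colored arc from $w$ and its other slot is on no colored arc. Suppose that the ends of the rows meet at most $R$ colored arcs each, and that $h$ colors are clean on a $\gamma$ fraction of the rows.

If $d-k(w)-h\ge R/(1-8\gamma)$, Lemma~\ref{bundles} gives $d-k(w)$ clean bundles. Otherwise keep these $h$ colors as clean bundles. If $d-k(w)-h>0$, take that many original bundles that avoid them. From each, color one new arc on an unused edge, ending in a slot that is not yet a head. Choose it among pairs marked at rate $\ell^{10}/d$.

By (M1), the heads of the new arcs are spread and number at most $\ell^{O(1)}\eps d$ at each vertex. So the choices are always possible, and clean bundles keep half of their rows. The bound $R$ becomes at most $(1+9\gamma)R+o^*(d)$ with each height, so it stays $o^*(d)$.

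\step{Step 4: from arcs to a coloring.} The arcs of each color form directed paths and even cycles. Keep alternate arcs, starting with the first arc of each path. This gives a proper partial coloring that occupies every former tail slot. Each $w\in W$ has at least as many intact clean bundles as uncolored edges, so we can sweep $W$ by Lemma~\ref{sweep}.

Let $P(v)$ be the set of free colors in $C(v)$. Then (T1) and (T2) hold. The \emph{excess} of $v$ is $|P(v)|$ minus its uncolored degree. It equals the number of occupied slots outside $C(v)$ minus $k(v)$, so it is at least the surplus of $v$. Let $q\le d$ be the number of \emph{odd} colors, those in an odd number of palettes. The total excess has the parity of $q$. Let $b=o^*(d)$ bound all excesses and all $|\Gamma\setminus P(v)|$.

\begin{lemma}\label{trim}
Suppose that there are $\Sigma\ge q+100b$ units of excess such that each global color is in the palette at the vertices of at least $0.9\Sigma$ of them. Then the palettes can be reduced so that (T1)--(T3) hold.
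\end{lemma}
\begin{proof}
By Hall's theorem the odd colors can be matched to these units, since any more than $b$ colors reach every unit. Delete each odd color at its unit. The remaining units of excess are even in number, and no vertex has more than half of them. Pair them off between different vertices, and for each couple delete a random common color. The deleted slots are spread.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{global} in Case A]
By mixing, $o^*(\iota)$ deficient slots are at vertices with $\theta d/10$ neighbors in $W$, and $\sum_ce(D_c,Z_c)=o^*(\iota d)$. Each deficient slot misses at least $0.49\theta d$ crossing edges. Truncation keeps at least a $\kappa$ fraction of each bonus. So the total surplus is at least $\kappa\theta\iota/4>10d$.

Every edge with a global color $c$ meets $Z_c\cup W$. So, by \eqref{even}, the color $c$ is missing from $O(\iota/(\eta^{0.1}d))$ palettes. These vertices have total surplus $O(\eta^{0.3}\iota)$, and Lemma~\ref{trim} applies.
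\end{proof}

\subsection{Case B with room to spare}

In Case B we need a more precise count. Here $Z_c=D_c$, the set $W$ has size $O(M\eta^{-0.1})$, and all its heights are $1$. In Steps 1 and 3, discard the rows that end at one of the at most $M\sqrt d$ vertices with more than $\sqrt d$ deficient slots. The arcs into the end of any other row, or into a vertex of $W$, have average list size $O(\eta d)$. So each vertex of $W$ meets at most $\ell^{O(1)}\eps d$ colored arcs, and $W$ meets $o^*(d)$ in total. After the sweep, greedily occupy each free deficient slot outside $W$ of load at least $\kappa^{1/2}$, adding at most $2\kappa d$ edges at any vertex. This preserves (T1) and (T2), because each color gains at most $\sqrt d$ edges.

Define the \emph{credit} of a global color to be the number of its free slots in $W$, plus the sum of $1-\text{load}$ over its deficient slots outside $W$. The second terms add up to at most the total surplus plus $o^*(d)$. A vertex of $W$ has no more free global slots than non-global edges. Each non-global edge that the sweep colors from $W$ to $V\setminus W$ adds a unit of excess there. So the surplus and these units together number
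\[\Sigma\ge\sum_c\text{credit}(c)-o^*(d).\]
A vertex holds at most $3M+|W|$ of them, and a color is missing from $O(\sqrt d)$ palettes. An odd color has a free slot in $D_c\cup W$, so its credit is at least $1-\kappa^{1/2}$.

Fix a negligible $\eta_0$ such that $\eta_0^2$ exceeds $b/d$, $\kappa^{1/2}$ and all these relative errors. Take negligible $\eta_0\ll\eta_1\ll\eta_2\ll\mu$. By Lemma~\ref{trim}, we are done if the credits sum to at least $q+\eta_0d/4$. From now on, call a global slot \emph{thin} if its load is below $\mu$. Call a vertex \emph{large} if it has at least $\eta_1d$ thin slots, and \emph{small} otherwise.

Suppose that $\eta_0d$ colors each have two thin slots. The sweep occupies a given thin slot in $W$ with probability at most $\ell^{O(1)}\mu$, and the arcs occupy at most $\eta_0^2d$ of them. So we may assume that almost all of these colors have credit at least $1.8$, and we are done. Otherwise set these colors aside. Among the other global colors, take a maximal partial coloring $N$ in which each pair contains a thin slot at a small vertex.

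Suppose that some vertex $u$ has degree at least $3\eta_1d$ in $N$. Run the construction with $u$ added to $W$. Take $\eta_1d$ of its $N$-edges whose thin slots lie outside $W$, and color the available ones just before the sweep. At least half of these thin slots are now occupied. Each contributes at least $0.9$ of credit that is not needed for an odd color, so again we are done.

\subsection{The critical case}

It remains to treat the following situation, in which we start afresh from $N$. After removing from $\Gamma$ the colors that were set aside, $s\le2\eta_0d$ and each global color has at most one thin slot. The coloring $N$ has maximum degree below $3\eta_1d$. We use Galvin's theorem in its kernel form.

\begin{lemma}[Galvin \cite{Gal}]\label{galvin}
Linearly order the edges at each vertex of a bipartite graph. If each edge has more colors in its list than the total number of edges preceding it at its two ends, then the graph can be colored from its lists.
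\end{lemma}

Each vertex will get exactly $s$ \emph{base} edges, with non-global colors. Every other colored edge will get a \emph{role}, a global color that is deleted from the palettes of both ends. Initially every palette is $\Gamma$, and an edge with a global color has that color as its role. Once all roles are assigned, (T3) holds automatically.

Redefine $W$ to be the set of vertices with at least $\eta_1d$ deficient slots. It contains the at most $1/\eta_1$ large vertices, and $|W|\le M/\eta_1$. Call a vertex \emph{plain} if it is outside $W$ and has at most $\sqrt d$ thin slots and at most $\sqrt d$ edges of $N$. All but $O(\sqrt d)$ vertices are plain.

\step{Step 1: demands.} For small $v$, let $k(v)$ be the number of its free thin slots. By maximality of $N$, their colors are on no uncolored edge at $v$. Each of its other free global colors is a bundle.

Let $w$ be large, with $k_0$ thin colors. Let $j$ be the largest integer such that $2\mu d$ edges at $w$ each carry at least $j$ of them. Then $j\le k_0/2$, and we put $k(w)=k_0-j$. Lemma~\ref{bundles} gives $4j$ $(\mu d/16)$-bundles of thin colors. Keep the $j$ with fewest colors, and call the other thin colors, at least $3k_0/4$ of them, \emph{spare}. Together with the non-thin colors, we have $|\Gamma|-k(w)$ bundles.

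Call an uncolored edge \emph{good} if both ends are small, or if it joins a large $w$ to a small vertex and carries at most $j$ thin colors of $w$. On each good edge $uv$, fix a \emph{short list} of $s+k(u)+k(v)$ non-global colors. Note that $\sum k(v)\le d$. Put $k'(v)=\min\{k(v),\eta_2d\}$, and take a fresh random balanced partition $(A,B)$.

\step{Step 2: large vertices.} Let $z$ be a vertex of largest demand, provided that $k(z)\ge0.45d$; otherwise ignore all that concerns $z$. First color each edge from $z$ to a large vertex $w$. If it has $d/100$ global colors, use one. Otherwise, since short lists at $w$ have size at most $0.51d$, we can use a non-global color that is in at most two thirds of the short lists on crossing edges at $w$. Give this edge a spare color of $z$ as its role, and regard the edges at $w$ whose short lists contain its color as no longer good.

At each large $w$, set aside $s+k'(w)$ good crossing edges to plain vertices. Of these, $s$ are base edges, and the others are directed away from $w$ and labeled $1,\dots,k'(w)$. Choose them greedily so that each plain vertex is used at most $100$ times, and so that the base edges and those with labels up to $\sqrt d$ all have different ends. Call these ends \emph{guarded}. There are at most $3\eta_0d/\eta_1$ of them.

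Next, each large $w$ colors $k(w)-k'(w)$ \emph{own} edges; at $z$ we count the non-global edges above among them. It leaves untouched a random $\mu^2/4$ fraction of its edges, so that each bundle keeps $\mu^3d/100$ rows. A vertex $w\ne z$ uses non-global colors on good edges to plain, unguarded vertices. The vertex $z$ may also use spare colors. It begins with those of its eligible edges that are not good or whose ends are guarded or not plain. There are at most $3\mu d$ of these, each with at least $0.3d$ spare or non-global colors. At a guarded end it avoids the short list of the edge that guards it. At a non-plain end it assigns a spare role at once.

There is one exception. If $k(z)>(1-\mu^2)d$, then $z$ first greedily colors one edge to a plain vertex from each intact bundle. It then treats all its remaining edges, apart from those set aside, as own edges. There are at most $k(z)-k'(z)$ own edges in all, and now we also allow their colors to be any unused thin colors.

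An own edge with a small end $u$ avoids each color that is in $\eta_2^2d$ short lists on edges from $u$ to small vertices. This excludes $O(\eta_1d/\eta_2^2)$ colors, and always leaves $\eta_2d/2$ choices. Choose uniformly at random among them. A small vertex meets at most $1/\eta_2$ own edges, and these hit at most $\eta_2d$ of its short lists to small vertices. The at most $d$ own edges hit $O(\eta_1d/\eta_2)$ of these lists from the other end. So all but $o^*(d)$ of the short lists at each small vertex are still entirely available.

\step{Step 3: the kernel method.} We add edges between small vertices, using only crossing edges with entirely available short lists. By Lemma~\ref{bip}, extend the base edges to $s$ disjoint perfect matchings, each containing one of those at each large vertex.

Give each small $v$ out-edges labeled $1,\dots,k(v)$, whose roles are its free thin colors. Their heads are to be small and unguarded, and different for edges with the same label. A role can be missing from at most one head's palette, because of $z$, and we avoid that head. For each label up to $100$ and each direction, use Lemma~\ref{bip}. If large vertices exist, then each side has at least $\eta_1d/5$ small vertices of demand $0$, and deleting some of them balances the sides. A larger label is needed by at most $d/100$ vertices, so these labels can be placed greedily, at most $100$ at each head.

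At each vertex, order first its out-edges by decreasing label, then its base edges, and then its in-edges by increasing label. Order the $s$ matchings oppositely in $A$ and in $B$. A base edge $uv$ is preceded by $s-1+k'(u)+k'(v)$ edges. An edge $v\to u$ with label $i$ is preceded by at most
\[(k'(v)-i)+k'(u)+s+\min\{i-1,300\}\]
edges. Each of these edges has $s+k'(u)+k'(v)$ available colors in its short list, except that one with a label above $\sqrt d$ may have lost $1/\eta_2$ more at its head. So Lemma~\ref{galvin} colors them all.

\step{Step 4: finishing $W$.} At $w\in W$, the base, own and outgoing edges spoil no bundle, and every other colored edge spoils at most one through its role. So, unless all its edges are colored, $w$ has at least as many intact bundles as uncolored edges, and at least $\mu^2d/2$ of the latter.

Greedily color the $O(|W|\sqrt d)$ uncolored edges from $W$ to non-plain vertices. Each has $\mu^2d/4$ available colors that are non-global or in both palettes. Give the non-global ones roles from both palettes, and use different roles throughout.

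Now treat each unfinished $w\in W$ in turn. Greedily give non-global colors to up to $\eta_1d$ more of its edges. If this stops early, assign their roles at once; no non-global color is then available at $w$. Each of the $m\ge\mu^2d/3$ remaining rows has $m-O(\eta_2d)$ available colors that are non-global or in both palettes. So Lemma~\ref{hall}, with $\zeta=\mu^4$ and no marking, colors them.

At each $w\in W$, the number of non-base edges still without a role equals the size of its palette. This number is $0$ or at least $\eta_1d/3$. All these edges end at plain vertices, whose palettes lack $O(\sqrt d)$ colors. Each color is missing from $O(|W|)$ palettes. So Hall's theorem assigns the remaining roles, one vertex $w$ at a time.

No palette now contains a thin slot. Each vertex outside $W$ has fewer than $\eta_1d$ deficient palette slots, each in at least $\mu d/2$ usable pairs, and there are at most $Md$ in total. Occupy them greedily, adding at most $2\eta_1d$ edges at any vertex. Every color is then missing from $O(\sqrt d)$ palettes, and (T1)--(T3) hold. This completes the proof of Proposition~\ref{global}.\qed

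\section{Proof of Theorem~\ref{main}}\label{sec:proof}

By Propositions~\ref{slack} and~\ref{structure}, our sequence of counterexamples has a subsequence satisfying (G) or (P). Propositions~\ref{private} and~\ref{global} rule out both. This proves the theorem for even $n$.

Let $n$ be odd. Then $d$ is even and $\chi'(G)=d+1$. By Vizing's theorem, the complement of $G$ has a matching of size $(n-d-1)/2$. Add this matching to $G$, and join a new vertex to the $d+1$ vertices that it misses. The result is a $(d+1)$-regular graph of even order. By Weyl's inequality, its nontrivial eigenvalues are at most $\lambda+\sqrt{d+1}$ in absolute value. Since $d\ge\log^Cn$, the even case applies after enlarging $C$, and so $\ch(G)\le d+1$.\qed

\section{Concluding remarks and open problems}

\begin{itemize}
\item We have not proved that $\ch(G)=\chi'(G)$ when $\lambda\le cd$ and $d$ is a large constant, which would extend Theorem~\ref{known} in its whole range. The dependence on $n$ enters through union bounds, through the potential in Lemma~\ref{flow}, and through the number of heights in Section~\ref{sec:construction}.
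\item The argument by sequences gives no explicit value of $C$. Tracking the parameters would give a very large one.
\item The total chromatic number of a graph is at most $\ch(G)+2$: color the vertices first, and delete their colors from the lists of their edges. So the graphs of even order in Theorem~\ref{main} also satisfy the Total Coloring Conjecture.
\end{itemize}

\end{document}
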